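\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\EA}{\operatorname{EA}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\val}{\operatorname{val}}

\title{Matroid Prophets against Almighty Adversaries\\
from Constantly Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a $(1/2-\varepsilon)$ matroid prophet inequality against an
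almighty adversary that needs only $O(\varepsilon^{-7})$ samples from
each value distribution, whatever the size and rank of the matroid.
The adversary sees all samples, values and random bits before ordering
the elements, and the benchmark is the ex-ante relaxation. The constant
$1/2$ is optimal. Against this adversary it was known only with full
knowledge of the distributions. From samples, the best guarantees were
$1/4-\varepsilon$ with logarithmically many samples and $2^{-310}$
with one.

We also show that one sample cannot give $1/2$, already in rank two.
One sample does give $1/2$ for fixed arrival orders, so the almighty
adversary is strictly stronger in the single-sample model. Finally, we
raise the one-sample guarantee to $2^{-58}$ and obtain a
$(1/2-\varepsilon)$ delegation mechanism from samples.
\end{abstract}

\section{Introduction}

In a matroid prophet inequality, elements with independent nonnegative
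values arrive one at a time. An algorithm irrevocably selects an
independent set and is compared with the expected offline optimum.
With known distributions the optimal ratio is one half~\cite{KW}.

Two assumptions behind this result have recently been removed, one at
a time. Abdi, Banihashem, Hajiaghayi and Mittal~\cite{ABHM} keep the
ratio $1/2$ against an \emph{almighty} adversary, which chooses the
order after seeing the whole realization. Their algorithm needs the
distributions. In the other direction, one sample from each
distribution gives $1/2$ if the order is fixed in
advance~\cite{ABHMa,ABHHMS}.

Much less was known when both assumptions are dropped. On $n$ elements
and rank $r$, the ratio $1/4-\varepsilon$ is achievable with
$O_\varepsilon(\log n+\log r\log^2\log r)$ samples~\cite{Fu,FSZ26},
and one sample gives $2^{-310}$~\cite{OpenAI}. The natural common
strengthening of all these results would be the ratio $1/2$, from one
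sample, against the almighty adversary. We show that this statement is
false, and that it becomes true up to $\varepsilon$ once a constant
number of samples is allowed.

\subsection{Our results}

Let $M$ be a finite matroid on $E$. Element $g$ has a value $X_g\ge0$
with unknown law $D_g$, independently of the others. Let $\OPT_M(X)$
be the largest value of an independent set, and assume it has finite
expectation. The ex-ante relaxation $\EA(M,D)$ is recalled in
Section~\ref{sec:prelim}.

\begin{theorem}[Constantly many samples]\label{thm:main}
For every integer $B\ge100$ there is a randomized online algorithm
that uses at most $2B^7$ samples from each $D_g$ and, on every matroid,
satisfies
\[
 \E\Big[\min_{\pi}\ALG(X,\pi)\Big]
 \ge\Big(\frac12-\frac{28}{B}\Big)\EA(M,D)
 \ge\Big(\frac12-\frac{28}{B}\Big)\E[\OPT_M(X)].
\]
In particular, $O(\varepsilon^{-7})$ samples give the ratio
$1/2-\varepsilon$.
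\end{theorem}

The expectation is over samples, values and random bits, and the
minimum over orders $\pi$ is taken after all three are fixed. Before
the first arrival the algorithm chooses a direct sum of minors of $M$
and a set of acceptable values for each element. It then runs greedy.

\begin{theorem}[One sample does not give one half]\label{thm:lower}
There are a matroid of rank two and a constant $c>0$ such that no
single-sample algorithm, even a randomized one, guarantees
$(1/2-c)\E[\OPT_M(X)]$ on this matroid against the almighty adversary.
\end{theorem}

Rank two is the smallest possible, since one sample gives $1/2$ in
rank one~\cite{RWW}. Theorem~\ref{thm:main} has two further
consequences.

\begin{corollary}\label{cor:one}
On every matroid, one sample per element suffices to guarantee
$2^{-58}\E[\OPT_M(X)]$ against the almighty adversary.
\end{corollary}

\begin{corollary}\label{cor:delegation}
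In the matroid delegation model of~\cite{ABHM}, a principal with
$O(\varepsilon^{-7})$ samples of each of her values can announce a menu
worth $(1/2-\varepsilon)\EA(M,D)$ in expectation. This holds for every
best response of an agent with strictly positive, arbitrarily
correlated utilities.
\end{corollary}

\paragraph{Optimality and computation.}
No ratio above $1/2$ is possible, even in rank one with known
distributions. We do not determine whether some fixed number of
samples gives exactly $1/2$, nor the best one-sample ratio. We have not
optimized the exponent $7$. The algorithm runs in polynomial time with
an independence oracle.

\subsection{Related work and the role of the model}

\paragraph{Known distributions.}
Greedy contention resolution gives $1/4$ against the almighty
adversary~\cite{FSZ21}. Kalantarzadeh and Pashkovich~\cite{KP} obtain
$1/2$ from fixed thresholds on a direct sum of minors, and~\cite{ABHM}
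proves this ratio for realization-dependent orders. We reuse two ideas
from~\cite{ABHM}. One is to split values into a threshold and an
excess. The other is that an element not spanned by the other eligible
elements lies in every eligible basis. Unlike the algorithm
of~\cite{ABHM}, ours is randomized and loses $\varepsilon$.

\paragraph{Samples.}
The sample model is due to Azar, Kleinberg and Weinberg~\cite{AKW}.
The algorithms of~\cite{Fu,FSZ26} learn a contention resolution scheme.
That route cannot give Theorem~\ref{thm:main}, because constantly many
samples do not yield any constant-selectable scheme for general
matroids~\cite{Obl}. Dughmi, Livanos and Nuti~\cite{DLN} show that one
sample does not give a $1/2$-balanced online scheme for a single item.
Their proof, like that of Theorem~\ref{thm:lower}, uses tight instances
to force the algorithm's behavior. Their obstruction does not apply to
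prophet inequalities.

\paragraph{The closest construction.}
Section~\ref{sec:chain} adapts the construction of the OpenAI
preprint~\cite{OpenAI}. From it we take the candidate filter, density
expansions, guards, and two-stage layers chosen by a parity (see
also~\cite{FSZ15}). We also take the generator bound, the telescoping
of conditional ranks, and the idea of a union bound over patterns. The
analysis in~\cite{OpenAI} protects an element with a small constant
probability. We need probability $1-\varepsilon$, which
Lemma~\ref{lem:thin} provides. Its proof is a hybrid argument in the
style of~\cite{OSSS}. The threshold process of Section~\ref{sec:prices}
has no counterpart in~\cite{OpenAI}. It is a variant of the
multiplicative price updates familiar from online primal--dual
algorithms~\cite{BN}.

\paragraph{Organization.}
Section~\ref{sec:tech} outlines the proofs and Section~\ref{sec:prelim}
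fixes notation. Sections~\ref{sec:chain} and~\ref{sec:prices} prove
Theorem~\ref{thm:main}. Section~\ref{sec:one} treats one sample, and
Section~\ref{sec:deleg} covers delegation and running time.

\section{Our approach and techniques}\label{sec:tech}

\subsection{Reaching one half from samples}

A rare and very valuable element may never appear in the samples. So
\emph{every} element must remain available about half of the time, and
the excess-based thresholds of~\cite{ABHM} cannot simply be estimated.

\paragraph{Let the thresholds walk.}
We keep a chain of flats with one threshold per layer and test it on a
fresh sample vector. An element spanned by the eligible elements of its
layer moves up one level, and every other element moves down one level.
The result is again a chain of flats. An element that has not climbed
above its starting level has moved down at least half of the time, and
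a downward move certifies that it was available. A potential argument
shows that the eligible elements also pay half of the total threshold
value of the rank. These are the two halves of the benchmark.

\paragraph{Start from a coarse chain.}
A bounded number of rounds covers only a bounded range of values. We
therefore first build a coarse chain that fixes each element's scale,
and run the walk within groups of scales. An element that climbs out of
its range is being blocked by values far above its scale. It is moved
permanently to a \emph{core}, where only such values are accepted.

\paragraph{Spend the factor two once.}
In the core we merge pairs of coarse layers and serve only the outer
member of each pair. A random parity makes each element served with
probability $1/2$, and we show that a served element is almost always
available. Thus the parity in the core replaces the factor two of the
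walk. The two losses are not multiplied.

\subsection{Why one sample is not enough}

A single sample is always consistent with a deterministic instance. On
such instances a ratio of $1/2$ leaves no slack, so each of the two
heaviest sampled elements must be accepted with probability exactly
$1/2$. One family of perturbed instances forces these two events almost
to coincide. Another instance shows that they cannot.

\section{Model and preliminaries}\label{sec:prelim}

\subsection{Matroids, samples and the benchmark}

We write $r$ and $\cl$ for rank and closure in $M$, and $S+g$, $S-g$
for adding and removing an element. Loops are deleted, and $n=|E|\ge1$.
A \emph{sample vector} is an independent copy of $X$. The algorithm
knows $M$ and receives its sample vectors before the first arrival.

The benchmark $\EA=\EA(M,D)$ is the supremum of
$\sum_g\E[X_ga_g(X_g)]$ over measurable $a_g:[0,\infty)\to[0,1]$ such
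that $z_g=\E a_g(X_g)$ satisfies $\sum_{g\in F}z_g\le r(F)$ for all
$F\subseteq E$. We abbreviate $\OPT=\E[\OPT_M(X)]$. It is standard that
$\OPT\le\EA\le\sum_g\E X_g<\infty$; see~\cite[Section 3.3]{ABHM}.

\subsection{Static rules}

A \emph{static rule} consists of a chain of flats from $E$ down to
$\varnothing$ and a set of acceptable values for each element.
Consecutive flats $F\supseteq F'$ define the \emph{layer} $(M|F)/F'$.
An element is \emph{eligible} if its value is acceptable. The rule
accepts an eligible arrival whenever this preserves independence in its
layer. Let $\val(X)$ be the sum, over the layers, of the least value of
a basis of the eligible elements.

\begin{lemma}[{\cite[Sections 4.2 and 5.1]{ABHM}}]\label{lem:static}
A static rule selects an independent set of $M$ and earns at least
$\val(X)$ in every order. Let $R$ be the eligible set of a layer
$(M|F)/F'$. If $g\in R$ and $g\notin\cl(F'\cup(R-g))$, then every basis
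of $R$ in this layer contains $g$.
\end{lemma}

\begin{proof}
The set chosen in a layer is independent over $F'$, and $F'$ contains
everything chosen in deeper layers. Greedy ends with a basis of $R$. A
basis avoiding $g$ would span $g$ over $F'$.
\end{proof}

\section{A coarse chain of flats}\label{sec:chain}

Fix an integer $B\ge100$ and put $\delta=1/B$. A value has \emph{class}
$h\ge0$ if it lies in $[B^h,B^{h+1})$. Values below $1$ have no class.
The unit of value is chosen in Section~\ref{sec:unit}.

We will construct flats $E=N_0\supseteq N_1\supseteq\cdots$, eventually
empty, and a set of \emph{admissible} values for each element. Put
$\lambda(g)=\max\{i:g\in N_i\}$. Call $g$ \emph{high} if
$X_g\ge B^{\lambda(g)+1}$. Let $A_i$ be the set of high elements with
$\lambda(g)=i$ and an admissible value. Call $g$ \emph{protected} if,
for $i=\lambda(g)$,
\[
 g\in A_i\quad\text{and}\quad g\notin\cl\big(N_{i+2}\cup(A_i-g)\big).
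\]

\begin{proposition}\label{prop:chain}
From $1+B^7$ sample vectors one can construct these objects so that
\begin{enumerate}[label=(\alph*)]
\item $\E\sum_{i\ge1}B^ir(N_i)\le B^4\OPT$;
\item the high elements have expected total value at most $\OPT$;
\item the high, unprotected elements have expected total value at most
$40\delta\OPT$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the chain}

\paragraph{Candidates.}
Let $S$ be the first sample vector and $O_i=\cl\{g:S_g\ge B^i\}$. A
value of class $h\ge1$ is a \emph{candidate} for $g$ if $g\notin O_h$.
If $X_g$ is a candidate, then $g$ lies in every optimum of the vector
obtained from $S$ by replacing $S_g$ with $X_g$. That vector has the
law of $X$, so
\begin{equation}\label{eq:cand}
 \sum_g\E[X_g;\ X_g\text{ is a candidate for }g]\le\OPT .
\end{equation}

\paragraph{Copies.}
The other $L=B^7$ sample vectors give $L$ \emph{copies} of each
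element. A copy is weighted by its sampled value $w$, and it belongs to
a flat when its element does. Independently mark every copy as a
\emph{witness} with probability $\delta$, as a \emph{guard} with
probability $\delta^5$, and as a \emph{test} with probability
$\delta^6$. Let $J_g$ be a uniformly random test copy of $g$, or a
uniformly random copy if $g$ has no test copy. Call $g$ \emph{blank} if
it has no test copy, or if $J_g$ is a witness or a guard. This has
probability at most $e^{-B}+\delta+\delta^5\le2\delta$.

Let $\Omega_h$ be the set of copies whose weight is a candidate of
class $h$. Let $W_h$ and $C_h$ be the witnesses and guards in
$\Omega_h$. Dropping the subscript denotes the union over $h$.
By~\eqref{eq:cand}, $\E w(\Omega)\le L\OPT$.

\paragraph{Expansions.}
Put $\pi_h=B^{h+3}$. For a flat $P$, let $\ex_h(P)$ be the largest
maximizer of
\[
 f(Q)=w(W_h\cap Q)-\pi_hr(Q)\qquad\text{over }P\subseteq Q\subseteq E.
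\]
It exists because $f$ is supermodular, and it is a flat because closing
a set does not decrease $f$. It is increasing in $P$. Indeed, let
$P\subseteq P'$ have largest maximizers $Q,Q'$. Then
$f(Q\cup Q')\ge f(Q')+f(Q)-f(Q\cap Q')\ge f(Q')$, so $Q\subseteq Q'$.
Optimality also gives
\begin{equation}\label{eq:sparse}
 w\big(W_h\cap(Q\setminus\ex_h(P))\big)
 \le\pi_h\big(r(Q)-r(\ex_h(P))\big)\qquad(Q\supseteq\ex_h(P)).
\end{equation}

\paragraph{Stages.}
Put $P_{0,h}=Q_{0,h}=E$. At stage $i\ge1$, set $Q_{i,i-1}=O_i$ and, for
$h=i,i+1,\ldots$,
\begin{equation}\label{eq:stage}
 P_{i,h}=\ex_h(Q_{i,h-1}),\qquad
 Q_{i,h}=\cl\big(P_{i,h}\cup(C_h\cap P_{i-1,h})\big).
\end{equation}
Let $N_i$ be the eventual value of $Q_{i,h}$ as $h$ grows. Induction on
$h$ and monotonicity give
\[
 P_{i,h}\subseteq Q_{i,h}\subseteq P_{i-1,h}\subseteq Q_{i-1,h}.
\]
So the $N_i$ decrease. They are empty once $i$ exceeds every sampled
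class.

Let $\nu_h(g)=\max\{i\le h:g\in P_{i,h}\}$, which is at most
$\lambda(g)$. A value of class $h$ is \emph{admissible} for $g$ if $g$
is not blank and $\nu_h(g)=\lambda(g)<h$.

Apart from $S$, the construction reads only the weights of witnesses
and guards. We may therefore couple $X$ so that $X_g=w(J_g)$ for every
non-blank $g$, and $X_g$ is a fresh draw for blank $g$. Given the
output of the construction, $X$ still has law $\prod_gD_g$.

\subsection{The rank of the chain}

\begin{lemma}\label{lem:gen}
For each $h\ge1$ there are $Z_h\subseteq W_h$ with
$|Z_h|\le w(W_h)/\pi_h$ and labels $\zeta:Z_h\to\{1,\ldots,h\}$ such
that
\[
 P_{i,h}=\cl\big(Q_{i,h-1}\cup\{z\in Z_h:\zeta(z)\ge i\}\big)
 \qquad(1\le i\le h).
\]
\end{lemma}

\begin{proof}
Go through $i=h,\ldots,1$, with $P_{h+1,h}=\varnothing$. The flat
$\cl(Q_{i,h-1}\cup(W_h\cap P_{i,h}))$ contains the same witnesses as
$P_{i,h}$, so it equals $P_{i,h}$ by optimality. Hence we can extend
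$Q=Q_{i,h-1}\cup P_{i+1,h}$ to a spanning set of $P_{i,h}$ with
$r(P_{i,h})-r(Q)$ witnesses. Give them label $i$. Since
$f(P_{i,h})\ge f(Q)$, their number is at most
$w(W_h\cap(P_{i,h}\setminus P_{i+1,h}))/\pi_h$. Sum over $i$.
\end{proof}

Write $Y_h=\bigcup_{k\ge h}C_k\cup\bigcup_{k>h}Z_k$. The lemma
and~\eqref{eq:stage} give
\begin{equation}\label{eq:span}
 N_i\subseteq\cl(P_{i,h}\cup Y_h)\quad(1\le i\le h),\qquad
 r(N_i)\le r(O_i)+\sum_{h\ge i}(|C_h|+|Z_h|).
\end{equation}

\subsection{Few high values are inadmissible}

Let $\Lambda_h$ be the set of copies $a\in\Omega_h$ such that
$\nu_h(a)<h$ and $a\in\cl(P_{\nu_h(a)+1,h}\cup Y_h)$.
By~\eqref{eq:span}, it contains every $a\in\Omega_h$ with
$\nu_h(a)<\lambda(a)<h$.

\begin{lemma}\label{lem:lift}
Given $S$ and all weights,
$\E\sum_hw(\Lambda_h)\le36\delta\,w(\Omega)$.
\end{lemma}

\begin{proof}
We first bound the witnesses in $\Lambda_h$, and then transfer the
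bound to all of $\Lambda_h$.

\emph{Witnesses.}
Drop the index $h$ from $P_{i,h}$ and $Y_h$. The copies of $\Lambda_h$
with $\nu_h=i-1$ lie in $Q\setminus P_i$, where
$Q=P_{i-1}\cap\cl(P_i\cup Y)$. Submodularity gives
\[
 r(Q)-r(P_i)\le\big[r(P_i\cup Y)-r(P_i)\big]
              -\big[r(P_{i-1}\cup Y)-r(P_{i-1})\big].
\]
Summing over $i$ and using~\eqref{eq:sparse}, we get
\begin{equation}\label{eq:insample}
 w(\Lambda_h\cap W_h)\le\pi_h|Y_h|.
\end{equation}

\emph{Counting the possible sets $\Lambda_h$.}
Condition also on the marks of the classes below $h$. This fixes the
chain $Q_i=Q_{i,h-1}$ for $0\le i\le h$. Give each element the label
$\max\{i:g\in Q_i\}$, and regard $Z_h$ as extra parallel elements with
labels $\zeta$. Take a basis $I$ of maximum total label, and let
$Z'=I\cap Z_h$. The set $I\setminus Z'$ is a maximum-label basis of
$M/Z'$, so we may replace it by a canonical one that depends only
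on $Z'$.

By Lemma~\ref{lem:gen}, the members of $I$ with label at least $i$ span
$P_i$. Thus $\nu_h(a)$ is the least label in the minimal subset
$I(a)\subseteq I$ that spans $a$. With $\omega=n+1$, the sum
\[
 \sigma(a)=\sum_{u\in I(a)}\omega^{-2\,\mathrm{label}(u)}
\]
satisfies $\omega^{-2\nu_h(a)}\le\sigma(a)<\omega^{1-2\nu_h(a)}$. It is
an affine function of the variables $\omega^{-2\zeta(z)}$, $z\in Z'$,
and its coefficients depend only on $Z'$ and $a$.

Repeat this with the chain $\cl(Q_i\cup Y)$. We obtain
$Z''\subseteq Z_h$ and an affine function $\sigma'(a)$ that encodes
$\max\{i\le h:a\in\cl(P_i\cup Y)\}$ in the same way. Consequently
\[
 \Lambda_h=\{a\in\Omega_h:\sigma(a)-\omega\sigma'(a)>0\}.
\]

Let $n_h=\sum_{k\ge h}|\Omega_k|$ and $\theta=\delta^3$. A list of at
most $n_h$ affine functions of $d$ variables has at most
$\sum_{j\le d}\binom{n_h}{j}\le\theta^{-d}(1+\theta)^{n_h}$ positivity
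patterns. So each triple $(Z',Z'',Y)$ of subsets of
$\bigcup_{k\ge h}\Omega_k$ determines a family of at most
$\theta^{-m}(1+\theta)^{n_h}$ sets, where $m=|Z'|+|Z''|+|Y|$. These
families do not depend on the marks of class $h$ or higher. Summing
over all triples and all members of their families,
\[
 \sum\theta^{2m}\le(1+\theta)^{4n_h}.
\]

\emph{Transfer.}
Put $u=w/B^{h+1}$, which is at most $1$ on $\Omega_h$. For a fixed
$\Lambda\subseteq\Omega_h$ we have
$\E\exp(\delta u(\Lambda)/2-u(\Lambda\cap W_h))\le1$. Since
$2\ln(1/\theta)\le B$, Jensen's inequality gives
\[
 \E\max\big[\delta u(\Lambda)/2-u(\Lambda\cap W_h)-Bm\big]
 \le4\theta n_h,
\]
where the maximum is over the same triples and sets. The actual triple
has $m\le2|Z_h|+|Y_h|$. Together with~\eqref{eq:insample}, this yields
\[
 \frac\delta2\,\E w(\Lambda_h)\le
 B^{h+1}\big(2B^2\,\E|Y_h|+2B\,\E|Z_h|+4\theta n_h\big).
\]
Geometric sums and Lemma~\ref{lem:gen} give
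\[
 \sum_hB^{h+1}|Y_h|\le2Bw(C)+2\delta^3w(W),\quad
 \sum_hB^{h+1}|Z_h|\le\delta^2w(W),\quad
 \sum_hB^{h+1}n_h\le2Bw(\Omega).
\]
Finally, $\E w(C)=\delta^5w(\Omega)$ and $\E w(W)=\delta w(\Omega)$.
Hence $\frac\delta2\sum_h\E w(\Lambda_h)\le(8+2+8)\delta^2w(\Omega)$.
\end{proof}

\subsection{Admissible elements are almost always protected}

\begin{lemma}[Adaptive thinning]\label{lem:thin}
Let $G$ and $R$ be independent random subsets of a finite ordered set
$\Pi$. Each point $a$ lies independently in $G$ with probability $x$
and in $R$ with probability $y_a\le\delta x$. Let $U\subseteq\Pi$ be
such that the event $a\in U$ is determined by the part of $G$ before
$a$. Put $G'=(G\setminus U)\cup(R\cap U)$. For every increasing family
$\mathcal E$ of subsets of $\Pi$,
\[
 \Prb[G\notin\mathcal E,\ G'\in\mathcal E]
 \le\frac{\delta}{1-\delta}
 \big(\Prb[G\in\mathcal E]-\Prb[G'\in\mathcal E]\big).
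\]
\end{lemma}

\begin{proof}
Change $G$ into $G'$ one point at a time, from first to last. Consider
the step at $a$. Let $q_a$ be the probability that $a\in U$ and that
$a$ is pivotal for membership of the current set in $\mathcal E$. This
event depends on $G$ and $R$ before $a$, and on $G$ after $a$. It is
therefore independent of the two bits at $a$.

The step enters $\mathcal E$ with probability $q_ay_a(1-x)$ and leaves
$\mathcal E$ with probability $q_ax(1-y_a)$. The first is at most
$\delta$ times the second. So the expected numbers $N^+$ of entries and
$N^-$ of exits satisfy
\[
 N^+\le\delta N^-,\qquad
 N^--N^+=\Prb[G\in\mathcal E]-\Prb[G'\in\mathcal E].
\]
The event to be bounded requires at least one entry.
\end{proof}

\begin{lemma}\label{lem:safe}
Fix $e\in E$, and condition on $S$, all weights and $J_e$. With
probability at least $1-2\delta$ we have
$e\notin\cl(N_{i+2}\cup(A_i-e))$ for $i=\lambda(e)$.
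\end{lemma}

\begin{proof}
Condition also on the witnesses, and fix $i\ge0$. Let
$\Pi=\bigcup_{h>i}(\Omega_h\cap P_{i,h})$, ordered by class. A class-$h$
copy in $\Pi$ already lies in $P_{j,h}$ for every $j\le i$. So changing
guard marks inside $\Pi$ changes nothing in the first $i$ stages. Given
$\Pi$, the set $G=C\cap\Pi$ therefore still contains each point
independently with probability $\delta^5$.

For $H\subseteq\Pi$, let $\Psi(H)$ be the final flat of stage $i+1$
when $H$ is used as the guard set in~\eqref{eq:stage}. The map $\Psi$
is increasing, and $\Psi(G)=N_{i+1}$. Let $U$ consist of the class-$h$
copies in $\Pi$ that lie outside $P_{i+1,h}$, for all $h>i$. Membership
in $U$ depends only on guards of lower classes. Let $R$ be the set of
test copies in $\Pi$ of elements other than $e$, and define $G'$ as in
Lemma~\ref{lem:thin}.

Stage $i+2$ starts from a smaller flat, skips class $i+1$, and uses
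only guards in $G\setminus U$. Hence $N_{i+2}\subseteq\Psi(G')$. Every
$g\in A_i-e$ has $J_g\in R\cap U$, so $A_i-e\subseteq\Psi(G')$ as well.
Apply Lemma~\ref{lem:thin} with $\mathcal E=\{H:e\in\Psi(H)\}$ and
average over $\Pi$:
\[
 \Prb\big[e\notin N_{i+1},\ e\in\cl(N_{i+2}\cup(A_i-e))\big]
 \le2\delta\big(\Prb[e\in N_{i+1}]-\Prb[e\in N_{i+2}]\big).
\]
The right side telescopes over $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
We have $\sum_{i\ge1}B^ir(O_i)\le2\OPT_M(S)$. By~\eqref{eq:span},
\[
 \E\sum_{i\ge1}B^ir(N_i)\le2\OPT+2\E w(C)+2\delta^3\E w(W)
 \le(2+2B^2+2B^3)\OPT,
\]
which gives (a). A high value of class $h$ has $g\notin N_h\supseteq
O_h$, so it is a candidate. Thus (b) follows from~\eqref{eq:cand}.

A high element can be unprotected for three reasons. It may be blank;
by~\eqref{eq:cand} this costs at most $2\delta\OPT$. It may be
non-blank with an inadmissible value, in which case $J_g$ lies in some
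$\Lambda_h$. Since $J_g$ is uniform and independent of the sets
$\Lambda_h$, Lemma~\ref{lem:lift} bounds this cost by $36\delta\OPT$.
Finally it may be admissible but spanned. By Lemma~\ref{lem:safe}
and~\eqref{eq:cand}, this costs at most $2\delta\OPT$.
\end{proof}

\section{Thresholds and expected reward}\label{sec:prices}

\subsection{The selection rule}

\paragraph{Groups.}
Choose $b_0$ uniformly from $\{1,\ldots,B\}$, and call the numbers
$b_0,b_0+B,b_0+2B,\ldots$ \emph{endpoints}. Put $N_i=E$ for $i<0$. The
\emph{group} of an endpoint $b$ is $N_{b-B}\setminus N_b$.

We discard values below $1$, and values whose class is one of
$b-6,\ldots,b-1$ for some endpoint $b$. Write $\tilde X$ for $X$ with
the discarded values replaced by zero. For $g$ in group $b$, either
$\tilde X_g<B^{b-6}$ or $\tilde X_g\ge B^b$. In the second case we call
the value \emph{heavy}. An element with a heavy value is high.

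\paragraph{Training.}
Put $\beta=1+\delta$ and $T=B^4$. Before round $s=0,\ldots,T-1$, each
element either lies in the \emph{core} of its group or has a
\emph{level} $\ell_s(g)\le0$ with the parity of $s$. Initially all
elements have level $0$. In group $b$, level $\ell$ has the threshold
\[
 t(\ell)=B^{b-6}\beta^\ell .
\]
Let $K_s$ be the union of $N_b$ and the core. Let $F_s(\ell)$ be the
union of $K_s$ and the elements of the group with level at least
$\ell$. We suppress the dependence on $b$.

Round $s$ uses a fresh sample vector $X^s$. Let $R_\ell$ be the set of
elements of the group with level $\ell$ and $\tilde X^s_g\ge t(\ell)$.
An element of level $\ell$ \emph{rises} to level $\ell+1$ if it lies in
$\cl(F_s(\ell+2)\cup R_\ell)$. Otherwise it \emph{falls} to level
$\ell-1$. An element that rises from level $0$ joins the core and stays
there. Since
\[
 F_{s+1}(\ell+1)=\cl\big(F_s(\ell+2)\cup R_\ell\big)
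 \qquad(\ell\le0,\ \ell\equiv s\bmod2),
\]
all the sets $K_s$ and $F_s(\ell)$ are flats, by induction.

\paragraph{Online selection.}
Choose $s$ uniformly from $\{0,\ldots,T-1\}$, and choose an independent
fair parity. The algorithm runs the following static rule.
\begin{enumerate}
\item Outside the core of group $b$, use the flats $F_s(\ell)$. An
element of level $\ell$ is eligible if $\tilde X_g\ge t(\ell)$.
\item Between $K_s$ and $N_b$, use the flats $K_s\cap N_i$ with $i\le b$
of the chosen parity. A core element is eligible if its value is heavy
and admissible, $\lambda(g)$ has the chosen parity, and
$\lambda(g)\le b-2$.
\end{enumerate}
Concatenating the groups gives one chain from $E$ to $\varnothing$. Let
$\val_s$ be the value of this rule for a given $s$, and put
$\mathcal V=\frac1T\sum_s\E\val_s$.

\subsection{A bound for the worst eligible bases}

Condition on the coarse chain, the admissible sets and $b_0$ when
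defining
\[
 e_g(t)=\E(\tilde X_g-t)_+,\qquad
 m_g=\E[\tilde X_g;\ \tilde X_g\text{ is heavy}].
\]
Proposition~\ref{prop:chain}(b) gives $\E\sum_gm_g\le\OPT$. In round
$s$, let $d_\ell$ be the rank of the layer of level $\ell$, and let
$\rho_\ell$ be the rank of $R_\ell$ in that layer. Summing over all
groups, define
\[
 \Phi_s=\sum t(\ell)d_\ell,\quad
 G_s=\sum t(\ell)\rho_\ell,\quad
 U_s=\sum_{g\text{ falls}}e_g\big(t(\ell_s(g))\big),\quad
 H_s=\sum_{g\text{ in a core}}m_g .
\]

\begin{lemma}\label{lem:reward}
For each $s$, we have
$\E\val_s\ge\E[G_s+U_s+H_s/2]-\frac{41}2\delta\OPT$.
\end{lemma}

\begin{proof}
Given the state before round $s$, the vectors $X$ and $X^s$ have the
same law. For the layers outside the cores we may thus take $X=X^s$.
Every eligible basis of level $\ell$ has $\rho_\ell$ elements, each
worth at least $t(\ell)$. By Lemma~\ref{lem:static}, it also collects
the excess $(\tilde X_g-t(\ell))_+$ whenever
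$g\notin\cl(F_s(\ell+2)\cup(R_\ell-g))$. This event is independent of
$X_g$, and it holds whenever $g$ falls. These layers therefore
contribute at least $\E[G_s+U_s]$.

Now take a core element $g$ with a heavy value and
$\lambda(g)=i\le b-2$. Suppose that $g$ is protected and that $i$ has
the chosen parity. Its layer contracts $K_s\cap N_{i+2}$, and the
eligible elements of that layer lie in $A_i$. So $g$ belongs to every
eligible basis. The parity is independent of everything else.
Unprotected heavy values cost at most $40\delta\OPT$. Those with
$\lambda(g)=b-1$ cost at most $\delta\OPT$, by the choice of $b_0$ and
Proposition~\ref{prop:chain}(b). Hence the cores contribute at least
$\frac12(\E H_s-41\delta\OPT)$.
\end{proof}

The next lemma contains the two factors of two. Put
\[
 U_s^+=\sum_{g\text{ not in a core}}e_g\big(t(\ell_s(g)+1)\big).
\]

\begin{lemma}\label{lem:walk}
In every realization,
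\[
 \sum_{s<T}U_s^+\le2\sum_{s<T}U_s+\sum_gm_g,\qquad
 \sum_{B^3\le s<T}\Phi_s\le TB^{-B}\Phi_0+(1+\beta)\sum_{s<T}G_s .
\]
\end{lemma}

\begin{proof}
Fix $g$. A fall from level $\ell$ contributes $e_g(t(\ell+1))$ to
$U_s^+$, which is at most its contribution $e_g(t(\ell))$ to $U_s$. The
walk starts at level $0$. So each rise from a level $\ell<0$ can be
matched with its own earlier fall from level $\ell+1$, and the two
contribute the same amount to their respective sums. There is at most
one rise from level $0$, and $e_g(t(1))\le m_g$. This proves the first
inequality.

In round $s$, a rank of $\rho_\ell$ moves from level $\ell$ to
$\ell+1$, or into the core. The remaining rank $d_\ell-\rho_\ell$ moves
to level $\ell-1$. Therefore
\[
 \Phi_{s+1}\le\beta^{-1}\Phi_s+(\beta-\beta^{-1})G_s .
\]
Unroll this recursion, and use
$(\beta-\beta^{-1})/(1-\beta^{-1})=1+\beta$ and
$\beta^{-B^3}\le2^{-B^2}\le B^{-B}$.
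\end{proof}

\subsection{Comparison with the ex-ante benchmark}

\begin{proposition}\label{prop:unit}
$\mathcal V\ge(1/2-26\delta)\EA-n$.
\end{proposition}

\begin{proof}
Take a feasible ex-ante family $(a_g)$ with value $v$ and marginals
$z_g$. Given $b_0$, let $\tilde v=\sum_g\E[\tilde X_ga_g(X_g)]$. Each
class is discarded with probability $6\delta$, so
$\E\tilde v\ge(1-6\delta)v-n$.

Fix $s$. Give an element of level $\ell$ the price $t(\ell+1)$, and
give a core element the price $t(1)$. Then $\E[\tilde X_ga_g(X_g)]$ is
at most $z_g$ times the price, plus $e_g(t(\ell+1))$ or $m_g$
respectively. Within a group the prices increase along the chain
towards $K_s$. Summation by parts with $\sum_{g\in F}z_g\le r(F)$ gives
\begin{equation}\label{eq:bench}
 \tilde v\le\beta(\Phi_s+\Theta_s)+U_s^++H_s,
 \qquad\text{where }\Theta_s=\sum_bB^{b-6}r(K_s).
\end{equation}

Only heavy values are eligible at level $0$. So $r(K_s)$ is at most
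$r(N_b)$ plus the number of heavy values seen in group $b$ in earlier
rounds. Each such value is at least $B^b$.
Proposition~\ref{prop:chain} therefore gives
\[
 \E\Theta_s\le\delta^6(B^4+T)\OPT=2\delta^2\OPT .
\]
Also $\Phi_0\le\sum_bB^{b-6}r(N_{b-B})$, so
$B^{-B}\E\Phi_0\le\delta^6n+\delta^2\OPT$.

Sum~\eqref{eq:bench} over $B^3\le s<T$, divide by $T$, and apply
Lemmas~\ref{lem:walk} and~\ref{lem:reward}. Since
$2\le\beta(1+\beta)\le2+4\delta$, we obtain
\begin{align*}
 (1-\delta)\E\tilde v
 &\le(2+4\delta)\big(\mathcal V+\tfrac{41}2\delta\OPT\big)
   +\beta(3\delta^2\OPT+\delta^6n)+\delta^4\OPT\\
 &\le(2+4\delta)\mathcal V+42\delta\OPT+n .
\end{align*}
Taking the supremum over $(a_g)$ gives
$(2+4\delta)\mathcal V\ge(1-49\delta)\EA-2n$, and the claim follows.
\end{proof}

\subsection{Choosing the unit}\label{sec:unit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw $B$ further sample vectors, and let $\mu$ be their largest entry.
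Then $\E\mu\le B\OPT$. If $\mu>0$, run the algorithm above with values
measured in units of $\delta^2\mu/n$. The additive loss in
Proposition~\ref{prop:unit} becomes $\delta^2\mu$, whose expectation is
at most $\delta\OPT$.

If $\mu=0$, run greedy in $M$ on the positive values. This is also a
static rule. Let $q$ be the probability that some $X_g$ is positive. A
positive value is accepted whenever all other values vanish, so this
rule earns at least $(1-q)\sum_g\E X_g\ge(1-q)\EA$. If $q\le1/2$, this
suffices. If $q>1/2$, then $\Prb[\mu=0]\le2^{-B}\le\delta$.

In both cases $\E\val(X)\ge(1/2-28\delta)\EA$, and
Lemma~\ref{lem:static} gives the guarantee for the worst order. We used
$B+1+B^7+B^4\le2B^7$ sample vectors.
\end{proof}

\section{One sample}\label{sec:one}

\subsection{What a ratio of one half forces}

Let $M_0$ have rank two and $120$ parallel classes $\{i,i',i''\}$,
$i\in[120]$. Any two elements from different classes form a basis.
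Suppose Theorem~\ref{thm:lower} fails for $M_0$.

A randomized algorithm is a distribution over deterministic ones.
Restricted to integer values, the deterministic algorithms form a
compact metrizable space. On this space the worst-order reward for a
fixed sample and input is continuous. A weak limit therefore has ratio
$1/2$ on every finitely supported integer instance. Fix such an
algorithm.

Call an element \emph{present} if its value is positive. The adversary
will postpone all zero values, so we only consider \emph{sequences} of
distinct present elements.

\begin{enumerate}
\item[(P1)] If $i''$ is never present, then with probability at least
$1/2$ no sequence makes the accepted set span $i$.
\end{enumerate}
To see this, give $i''$ the value $V^2$ with probability $1/V$. The
sample misses it with probability $1-1/V$. When a spanning sequence
exists, the adversary plays it before $i''$. Divide the guarantee by
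$V$ and let $V\to\infty$.

Now order the elements as $1<\cdots<120<1'<\cdots<120'$, and give the
$j$th one the value $V^j$ when it is present. The elements $i''$ are
never present. An instance is then a list of presence probabilities. A
deterministic algorithm induces one of finitely many maps from a sample
set and a sequence to an accepted set. Pass to a subsequential limit,
as $V\to\infty$, of the law of this map. The limit satisfies (P1) and
the following property.

\begin{enumerate}
\item[(P2)] Let $z$ be present with positive probability. Suppose that
no heavier element can be present, or that exactly one can, and it is
always present and not parallel to $z$. Given that $z$ is present, with
probability at least $1/2$ it is accepted after every sequence of other
present elements.
\end{enumerate}
Indeed, let the adversary make the algorithm reject $z$ whenever it
can. By (P1), the heavier element, if any, contributes at most half of
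its value. The lighter elements contribute at most $2/V$ times the
value of $z$. So the ratio $1/2$ forces (P2) in the limit.

Let $f_z(S,R)$ be the probability that, on sample set $S$, the element
$z$ is accepted after every sequence from $R$. It decreases in $R$.
Letting the probability of $z$ tend to zero in (P2) gives
\begin{equation}\label{eq:hidden}
 \E f_z(S,R)\ge1/2 .
\end{equation}
Here $S$ and $R$ are independent draws from any instance that omits $z$
and meets the condition on heavier elements.

For $S\subseteq[120]$ with $|S|\ge2$, let $s_1>s_2$ be its two largest
elements. Let $I_j$ be the event that, on sample $S$, the element $s_j$
is accepted when it arrives first. For $s_1<x<y\le120$, define
\[
 \alpha(S)=\Prb[I_2\setminus I_1],\qquad
 \psi(S;x,y)=\Prb[\overline{I_1},\text{ and both elements of the
 sequence }(x,y)\text{ are accepted}].
\]

\begin{lemma}\label{lem:forced}
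On sample $S$, the following hold almost surely. Below,
$m,u,x,z\in[120]$.
\begin{enumerate}[label=(\roman*)]
\item $\Prb[I_j]=1/2$. In any sequence from $S$ that contains $s_j$,
this element is accepted exactly on $I_j$.
\item On $\overline{I_1}$, at most one element is accepted from any
sequence that avoids $s_1'$ and has at most one element heavier
than $s_1$.
\item Let $u\notin S$ and $u>s_2$. On $\overline{I_2}$, it is accepted
after every sequence from $S$. On $I_2$, it is rejected after some
sequence from $S$. In particular, $f_u(S,S)=1/2$.
\item If $s_2<m<s_1<z$, then $f_z(S,S+m)=0$.
\item If $s_1<x<z$, then $f_z(S,S+x)\le\psi(S;x,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply (P1) and (P2) to the deterministic instance $S$. The same
argument works for any sample set, possibly with primed elements, and
any element that is its heaviest, or its second heaviest and not
parallel to the heaviest.

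(ii) Let $s_1$ be always present. Let the other elements of $S$ and of
the sequence be present with probability $1/2$. For every possible
sample, $s_1$ is accepted as the first arrival with probability $1/2$,
by the preceding remark. By (P1), no sequence spans $s_1$ outside these
events. Two accepted elements would span it.

(iii) On $I_2\cap I_1$, the sequence $(s_1,s_2)$ fills the rank. On
$I_2\setminus I_1$, part (ii) shows that $u$ is rejected after $s_2$.
Inequality~\eqref{eq:hidden} for the deterministic instance $S$ then
forces acceptance on all of $\overline{I_2}$.

(iv), (v) On $I_2$, use (iii). On $I_1\setminus I_2$, the sequence
$(s_1,m)$ or $(s_1,x)$ fills the rank. On the remaining event, $m$ or
$x$ is accepted as the first arrival. Now apply (ii) or the definition
of $\psi$, respectively.
\end{proof}

By (i), $\alpha(S)$ also equals $\Prb[I_1\setminus I_2]$.

\subsection{The contradiction}

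\begin{lemma}\label{lem:psi}
For $s_1<x<y\le120$, we have $\psi(S;x,y)\le\alpha(S+y)$.
\end{lemma}

\begin{proof}
Let $S$ be always present, and let $x$ and $y$ each be present with
probability $\tau$. Apply~\eqref{eq:hidden} to $z=s_1'$. Unless the
sample contains both $x$ and $y$, the element $s_1$ is one of its two
largest, so $f_z\le1/2$. Samples containing both have probability
$\tau^2$, and there we use $f_z\le1$.

Two cases admit better bounds. If the sample is $S$ and both $x,y$ are
present, then $f_z\le1/2-\psi(S;x,y)$. If the sample is $S+y$ and $x$
is present, then $f_z\le\alpha(S+y)$. To check the second bound, use
the events $I_1,I_2$ of the sample $S+y$. On $I_2$, the element $s_1$
blocks $z$. On $\overline{I_2}\cap\overline{I_1}$, the element $x$ is
accepted by (iii), and then $z$ is rejected by (ii). Therefore
\[
 0\le\tau^2\Big[\tfrac12-(1-\tau)^2\psi(S;x,y)
 -(1-\tau)\big(\tfrac12-\alpha(S+y)\big)\Big].
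\]
Divide by $\tau^2$ and let $\tau\to0$.
\end{proof}

\begin{lemma}\label{lem:alpha}
If $s_2<m<s_1$ for some integer $m$, then
$\sum_{s_1<x<120}\alpha(S+x)\le3/2$.
\end{lemma}

\begin{proof}
Put $S'=S+m$. Let $S$ be always present, and let $m$ be present with
probability $1/2$. For every $z\in[120]$ above $s_1$,
Lemma~\ref{lem:forced} gives $f_z(S,S)=f_z(S',S')=1/2$ and
$f_z(S,S')=0$. So~\eqref{eq:hidden} forces
\begin{equation}\label{eq:one}
 f_z(S',S)=1,
\end{equation}
and it holds with equality.

Fix $s_1<x<y\le120$. Let $x$ be present with probability $\tau$ as
well, and take $z=y$. The terms of first order in $\tau$
in~\eqref{eq:hidden} give
\[
 \sum_{Q,R\in\{S,S'\}}\big[f_y(Q+x,R)+f_y(Q,R+x)\big]\ge4 .
\]
We bound the eight terms.
\begin{itemize}
\item $f_y(Q+x,R)\le1-\alpha(Q+x)$. On the event $I_2\setminus I_1$ of
this sample, $s_1$ is accepted, and then $y$ is rejected by (ii).
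\item $f_y(S,S'+x)=0$ by (iv), and $f_y(Q,Q+x)\le\psi(Q;x,y)$ by (v).
\item $f_y(S',S+x)\le\psi(S';x,y)$. By~\eqref{eq:one}, $x$ is accepted
both as the first arrival and after $s_1$. On $I_1$, the sequence
$(s_1,x)$ fills the rank.
\end{itemize}
With Lemma~\ref{lem:psi}, these bounds give
\[
 2\alpha(S+x)+2\alpha(S'+x)\le\alpha(S+y)+2\alpha(S'+y).
\]
Thus $\phi(x)=\alpha(S+x)+2\alpha(S'+x)$, which lies in $[0,3/2]$,
satisfies $\phi(x+1)\ge\phi(x)+\alpha(S+x)$. Sum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $S=\{1,3\}$ and $\eta=1/25$. In the sum of Lemma~\ref{lem:alpha},
at most $37$ terms exceed $\eta$. So we can choose $x<y$ in
$\{5,\ldots,43\}$ with $\alpha(S+x),\alpha(S+y)\le\eta$. Applying the
lemma to $S$ and to $S+x$, we can choose $z\in\{44,\ldots,119\}$ with
$\alpha(S+z),\alpha(S+x+z)\le\eta$. By Lemma~\ref{lem:psi}, each of
\[
 \psi(S;x,y),\quad\psi(S;x,z),\quad\psi(S;y,z),\quad\psi(S+x;y,z)
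\]
is at most $\eta$.

Let $S$ be always present, and let $x$ and $y$ each be present with
probability $1/2$. We claim the following upper bounds on $f_z$. Rows
are samples and columns are present sets.
\[
\begin{array}{lcccc}
\toprule
 & S & S+x & S+y & S+x+y\\
\midrule
S     & 1/2 & \eta     & \eta  & \eta\\
S+x   & 1   & 1/2      & 3\eta & 3\eta\\
S+y   & 1   & 1/2+\eta & 1/2   & 0\\
S+x+y & 1   & 1        & 1     & 1/2\\
\bottomrule
\end{array}
\]
The diagonal is (iii). The rest of the first row is (v), with
monotonicity in the present set. The zero is (iv). For the entry
$1/2+\eta$, the event $\overline{I_1}\cap\overline{I_2}$ has
probability $1/2-\alpha(S+y)$. On it, $x$ is accepted by (iii), and
then $z$ is rejected by (ii).

It remains to show $f_z(S+x,S+y)\le3\eta$. Apply~\eqref{eq:hidden} to
$y$ in the instance where $S$ is always present and $x$ has probability
$1/2$. With (iii) and (v), this gives
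$f_y(S+x,S)\ge1-\psi(S;x,y)\ge1-\eta$. So on sample $S+x$, outside an
event of probability $\eta$, the element $y$ is accepted both as the
first arrival and after $3$. On $I_2$, the sequence $(3,y)$ then fills
the rank. The event $I_1\setminus I_2$ has probability at most $\eta$.
On $\overline{I_1}$, both $y$ and $z$ are accepted with probability at
most $\psi(S+x;y,z)\le\eta$. This proves the claim.

The sixteen equally likely entries sum to $15/2+10\eta<8$, which
contradicts~\eqref{eq:hidden}.
\end{proof}

\subsection{A constant ratio}

The following reduction combines the simulation of~\cite{AKW} with the
filtering and thinning used in~\cite{ABHMa}.

\begin{proof}[Proof of Corollary~\ref{cor:one}]
With $B=128$, our static rule has $\E\val\ge\OPT/4$ and uses at most
$k=2^{50}$ samples. First fix a hidden weight vector $w$, breaking ties
by a fixed order. Put each element in a set $H$ with probability $1/2$.
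Let $U$ be the set of elements outside $H$ that are not spanned by
heavier elements of $H$. Then $w(U)$ has the same expectation as the
greedy optimum of $H$, so $\E w(U)\le\OPT_M(w)$. Moreover, $U$ contains
every element of the greedy optimum of $E$ that is outside $H$.

Draw $k+1$ independent bits of mean $q=1/(16k)$ for each element.
Multiplying them by $w_g$ on $U$, and by zero elsewhere, gives $k$
sample vectors and one online vector $X'$. To compute the samples we
need $w_g$ only if $g\in H$ or one of its first $k$ bits is set. Call
such elements \emph{revealed}, and reject them.

Run the static rule with values $X'$ on the other elements. Its output
extends to a basis of the eligible set in each layer by adding revealed
elements. So in every order it earns at least $\val(X')$ minus the
$X'$-value of the revealed elements. The expectation of this difference
is at least
\[
 \Big(\frac14\cdot\frac q2-kq^2\Big)\OPT_M(w)=2^{-58}\OPT_M(w).
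\]
Finally, let $w_g$ be the given sample if $g$ is revealed, and $X_g$
otherwise. The revealed set depends only on the random bits. So $w$ has
the law of $X$ and is independent of these bits.
\end{proof}

\section{Delegation and implementation}\label{sec:deleg}

In the model of~\cite{ABHM}, the principal announces a menu. An agent
who sees $X$ and has additive utilities $Y_g>0$ then proposes a set
from the menu. We use the known link between greedy rules and
delegation~\cite{BD,ABHM}.

\begin{proof}[Proof of Corollary~\ref{cor:delegation}]
The principal builds the static rule from her samples. She accepts a
proposal if its elements are eligible and it is independent in every
layer. Since all $Y_g$ are positive, every best response consists of a
basis of the eligible elements of each layer. Its value to the
principal is at least $\val(X)$, and the proof of
Theorem~\ref{thm:main} bounds $\E\val(X)$.
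\end{proof}

\paragraph{Running time.}
For rational values, each expansion $\ex_h$ takes at most $n+1$
submodular minimizations, which run in polynomial time~\cite{Sch}.
Classes with no witness or guard can be skipped. The number of stages
is at most the largest sampled class, which is polynomial in the bit
length of the input. Training, admissibility tests and online decisions
need only comparisons and closure computations. The algorithm therefore
runs in time polynomial in $n$, $1/\varepsilon$ and the bit length,
given an independence oracle.

\end{document}
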